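\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Div}{\mathcal{D}}
\newcommand{\vc}[1]{\boldsymbol{#1}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\japan{\langle}{\rangle}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclareMathOperator{\real}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Talbot Effect and\\ Carleson's Problem on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to the end point, the Sobolev regularity $s$ that makes periodic solutions of the Korteweg--de Vries equation converge almost everywhere to their initial datum. The critical exponent is $3/8$, in contrast with the exponent $1/4$ of the linear theory on the line. Above $3/8$ we compute the largest Hausdorff dimension of the divergence set. It is $4(1-2s)$, $3(1-2s)$ or $2(1-2s)$, according as the mean of the datum is irrational, rational and non-zero, or zero. For the curvature of closed vortex filaments the critical exponent is $1/3$. Finally, we show that Carleson's convergence theorem in $H^{1/4}$ is false for the periodic Schr\"odinger equation.
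\end{abstract}

\section{Introduction}

We are interested in how the Talbot effect acts on periodic waves of low regularity. Kumar, Ponce-Vanegas and Vega \cite{KPV} followed the fractional moments of a Schr\"odinger wave that starts from the Dirac comb. They found multifractal fluctuations carried by the rational times, and they asked about the Dirac comb in the non-linear setting. Here we follow the value of the wave at a fixed point, and we show that truncated Dirac combs decide when this value tends to the initial one.

Our main model is the Korteweg--de Vries (KdV) equation on $\T := \R/\Z$,
\begin{equation}\label{eq:KdV}
\begin{cases}
\partial_t u + \hbar^2\partial_x^3 u + u\,\partial_x u = 0\\
u(x,0) = f(x),
\end{cases}
\end{equation}
where $f$ is real and $\hbar := 1/(2\pi)$. Multiplying $x$ and $t$ by $2\pi$ gives the usual equation on $\R/2\pi\Z$. Bourgain proved that \eqref{eq:KdV} is globally well posed in $L^2(\T)$ \cite{Bou93}. Carleson's problem asks for which $s$ we have
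\begin{equation}\label{eq:conv}
\lim_{t\to 0^+}u(x,t) = f(x)
\end{equation}
almost everywhere whenever $f\in H^s$.

On the line, the answer for the linear Schr\"odinger equation is $s\ge 1/4$ \cite{Car,DK}, and the same exponent governs the Airy equation \cite{KePoVe}. On the circle, Moyua and Vega \cite{MV} proved that $s>1/3$ is sufficient and $s\ge 1/4$ is necessary for the Schr\"odinger equation; see \cite{CLS} for the non-linear equation and \cite{Dem} for level set estimates. Eceizabarrena and Yu \cite{EY} showed that $s\ge 1/4$ is also necessary for polynomial symbols of higher degree. The Schr\"odinger problem on $\T^d$, for $d\ge 2$, was recently solved in \cite{CGZ,FT2}.

Our first theorem gives the critical exponent for \eqref{eq:KdV}.

\begin{theorem}[Carleson's problem for KdV]\label{thm:KdV}
If $s>3/8$, then \eqref{eq:conv} holds almost everywhere for every real $f\in H^s(\T)$. If $0\le s<3/8$, then for every $f$ in a residual subset of $H^s(\T;\R)$ we have
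\begin{equation}\label{eq:blow}
\limsup_{t\to 0^+}\abs{u(x,t)} = \infty
\end{equation}
for almost every $x$.
\end{theorem}

The exponent can be read from the Talbot effect. Up to a continuous error, the non-linearity only translates the Airy evolution, with speed equal to the mean $c := \int_\T f$. A Dirac comb with $D$ teeth reappears at all the times $j/D^3$. Without translation the teeth always return to the same $D$ places. If $c$ is rational and non-zero they visit about $D^3$ places in a unit of time, and if $c$ is irrational they can visit about $D^4$. After truncation at frequency $N$ and normalization in $L^2$, the teeth have width $1/N$ and height $(N/D)^{1/2}$. When $N = D^4$ they sweep the whole circle, at height $N^{3/8}$.

This count suggests that the arithmetic of the mean can be seen in the set $\Div(f)$ where \eqref{eq:conv} fails; see Definition~\ref{def:div} for the precise meaning. Let us set
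\begin{equation*}
\nu(c) := \begin{cases}
4 & \textrm{if } c\notin\Q,\\
3 & \textrm{if } c\in\Q\setminus\{0\},\\
2 & \textrm{if } c = 0.
\end{cases}
\end{equation*}

\begin{theorem}[Dimension of the divergence set]\label{thm:dim}
Let $c\in\R$. If $3/8<s\le 1/2$, then every real $f\in H^s(\T)$ with mean $c$ satisfies
\begin{equation*}
\dim\Div(f)\le \nu(c)(1-2s).
\end{equation*}
Conversely, for every $0<s<1/2$ there is a real $f\in H^s(\T)$ with mean $c$ for which \eqref{eq:blow} holds on a set of dimension at least $\nu(c)(1-2s)$ if this number is at most one, and almost everywhere otherwise.
\end{theorem}

For comparison, in the linear theory on the line the largest dimension is $1-2s$ for $1/4\le s\le 1/2$ \cite{BBCR}. For the periodic Schr\"odinger equation, Eceizabarrena and Luc\`a \cite{EL} obtained the lower bound $2(1-2s)$.

One of the motivations in \cite{KPV} is the binormal flow $X_t = X_x\times X_{xx}$, which models a vortex filament parametrized by arc length. For a closed filament the total torsion produces a translation, as the mean does in \eqref{eq:KdV}. We take filaments of length one and denote their curvature by $\kappa$. The flow of a rough filament is defined through the Hasimoto transformation, which we recall in Section~\ref{sec:linear}.

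\begin{theorem}[Closed vortex filaments]\label{thm:filament}
If $1/3<s<1/2$ and the initial filament is a closed curve in $H^{2+s}$, then $\kappa(x,t)\to\kappa(x,0)$ as $t\to 0^+$ outside a set of dimension at most $3(1-2s)$, and this dimension is attained. If $0\le s<1/3$, then there is a closed curve in $H^{2+s}$ for which $\limsup_{t\to 0^+}\kappa(x,t) = \infty$ almost everywhere.
\end{theorem}

There is no such translation for periodic solutions of
\begin{equation}\label{eq:NLS}
i\partial_t v + \partial_x^2 v + \lambda\abs{v}^2v = 0, \qquad v(x,0) = f(x),
\end{equation}
where $\lambda\in\R$, and we do not determine the critical exponent of this equation. We can prove, however, that the answer differs from Carleson's answer on the line, already in the linear case $\lambda = 0$.

\begin{theorem}[Failure in $H^{1/4}$]\label{thm:endpoint}
Let $0<\sigma<1/3$. There are times $t_m\to 0^+$ and a function $f$ with
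\begin{equation*}
\sum_{n\in\Z}\japan{n}^{1/2}e^{(\log\japan{n})^\sigma}\abs{\hat f(n)}^2<\infty,
\end{equation*}
so that $f\in H^{1/4}(\T)$, such that the solution of \eqref{eq:NLS} satisfies $\limsup_m\abs{v(x,t_m)} = \infty$ almost everywhere.
\end{theorem}

Let us indicate where the tools come from. The positive results follow Bourgain's method for large values of exponential sums \cite{Bou89,Bou93}. The bound with $\nu = 4$ is close to the truncated restriction estimates for the curve $(n,n^3)$ in \cite{HL,HH}, and we claim no novelty for it. The new points are its sharpness and the better bounds for rational means. Descriptions of large cubic Weyl sums like our Lemma~\ref{lem:Weyl} can be found in \cite{BPPSV,BCS}. Data with frequencies in an arithmetic progression were used as counterexamples in \cite{CLS}. Behind the positive part of Theorem~\ref{thm:filament} is the estimate of Moyua and Vega, whose exponent was already known to be sharp for suitable perturbations of the symbol $n^2$ \cite{FRW,FT1}.
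\\[2mm]
\indent{\bf Structure of the paper:}
\begin{itemize}
\item In Section~\ref{sec:linear} we replace the non-linear flows by linear flows with a translation.
\item In Section~\ref{sec:upper} we count the points where a linear solution can be large, and we bound the dimension of its divergence set.
\item In Section~\ref{sec:comb} we build divergent solutions from Dirac combs, and we prove Theorems~\ref{thm:KdV}, \ref{thm:dim} and \ref{thm:filament}.
\item In Section~\ref{sec:endpoint} we prove Theorem~\ref{thm:endpoint}.
\end{itemize}

The following questions are not answered here:
\begin{enumerate}
\item Does \eqref{eq:conv} hold almost everywhere for KdV when $s = 3/8$?
\item For a fixed rational mean, Theorem~\ref{thm:dim} places the critical exponent in $[1/3,3/8]$ if $c\neq 0$, and in $[1/4,3/8]$ if $c = 0$. Are the left end points the true values?
\item Is $s>1/4$ sufficient for \eqref{eq:NLS}?
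\end{enumerate}

\subsection*{Notation}

\begin{itemize}
\item \textit{Relations:} $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$. We write $A\lessapprox B$ if $A\le C_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$. Constants may depend on the fixed parameters $c$, $s$ and $\eta$.
\item \textit{Miscellaneous:} $e(x) := e^{2\pi ix}$, $\japan{n} := (1+n^2)^{1/2}$, and $\dim$ is the Hausdorff dimension. Distances between points of $\T$ are taken modulo one.
\item We fix a smooth, even function $0\le\varphi\le 1$ which equals one on $[-1,1]$ and is supported in $[-2,2]$. We set $(S_lg)^\wedge(n) := \varphi(n/2^l)\hat g(n)$ for $l\ge 0$.
\end{itemize}

\section{Linear Flows}\label{sec:linear}

In this section we say what the value of a rough solution at a point is, and we remove the non-linearities.

\begin{definition}\label{def:div}
The value of $g\in L^2(\T)$ at $x$ is $\lim_l S_lg(x)$, whenever the limit exists. A point $x$ is a point of convergence of $u\in C(\R;L^2(\T))$ if $u(x,t)$ exists for all small $t\ge 0$ and tends to $u(x,0)$ as $t\to 0^+$. The remaining points form the divergence set.
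\end{definition}

The value exists almost everywhere, and it is the usual one if $g$ is continuous. Upper limits such as \eqref{eq:blow} are taken along times at which the value exists.

For $k\in\{2,3\}$ and $c\in\R$ we define
\begin{equation*}
U^{k,c}_tf(x) := \sum_{n\in\Z}\hat f(n)\,e\big(n(x-ct)+n^kt\big).
\end{equation*}
To treat both degrees together we put $\nu := \nu(c)$ if $k = 3$, and $\nu := 3$ if $k = 2$.

\begin{lemma}\label{lem:smoothing}
If $f\in L^2(\T)$ is real and has mean $c$, and $u$ solves \eqref{eq:KdV}, then $u(x,t)-U^{3,c}_tf(x)$ is continuous in $(x,t)$.

If $f\in H^s(\T)$, with $s>1/6$, and $v$ solves \eqref{eq:NLS}, then there is $\omega\in\R$ such that
\begin{equation*}
v(x-4\pi\theta t,t) - e^{i\omega t}\,\overline{U^{2,2\theta}_{2\pi t}\bar f(x)}
\end{equation*}
is continuous in $(x,t)$ for every $\theta\in\R$.
\end{lemma}
\begin{proof}
We use two smoothing theorems of Erdo\u gan and Tzirakis. The first \cite{ET1} says that if $w$ solves \eqref{eq:KdV} with a real datum $g\in L^2$ of mean zero, then $w-U^{3,0}_tg\in C(\R;H^a)$ for every $a<1$. We apply it to $g = f-c$ and note that $u(x,t) = c+w(x-ct,t)$.

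The second \cite{ET2,ET3} says that, for $s>0$ and $a<\min\{2s,1/2\}$, we have $v-e^{i\omega t}e^{it\partial_x^2}f\in C(\R;H^{s+a})$, where $\omega = 2\lambda\norm{f}_2^2$. If $s>1/6$ we can take $s+a>1/2$. A comparison of Fourier series shows that $e^{it\partial_x^2}f(x-4\pi\theta t)$ is the conjugate of $U^{2,2\theta}_{2\pi t}\bar f(x)$. In both cases the Sobolev embedding gives the continuity.
\end{proof}

We now recall the transformation of Hasimoto \cite{Has}. A closed curve of length one in $H^{2+s}$, with $0\le s\le 1$, has a unit tangent $T$ and a parallel normal frame $\vc n = \vc e_1+i\vc e_2$, which satisfy
\begin{equation}\label{eq:frame}
X' = T,\qquad T' = \real(\bar\psi\,\vc n),\qquad \vc n' = -\psi T.
\end{equation}
After one turn $\vc n$ and $\psi$ are multiplied by $e(\theta)$, for some $\theta\in\R$. When the torsion is defined, $2\pi\theta$ is its integral. Since the frame is in $H^1$, the function $f := e(-\theta x)\psi$ belongs to $H^s(\T)$. Under the binormal flow $\psi$ solves the equation in \eqref{eq:NLS} with $\lambda = 1/2$, so a Galilean transformation gives
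\begin{equation}\label{eq:curvature}
\kappa(x,t) = \abs{\psi(x,t)} = \abs{v(x-4\pi\theta t,t)},
\end{equation}
where $v$ is the periodic solution with datum $f$. For rough curves we take \eqref{eq:curvature} as the definition of $\kappa$, with $v$ the global solution of \cite{Bou93}.

We will use several times the following standard inequality. If $\{g_t\}$ is a family of trigonometric polynomials of degree at most $N$, the points $x_1,\dots,x_R\in\T$ are $1/N$-separated, and $1\le p<\infty$, then
\begin{equation}\label{eq:sampling}
\sum_{i}\sup_t\abs{g_t(x_i)}^p\lesssim N\int_\T\sup_t\abs{g_t(x)}^p\,dx.
\end{equation}
Indeed, $g_t$ is reproduced by a kernel bounded by $CN(1+N\abs{x})^{-2}$, and we apply H\"older's inequality. For a single polynomial and $p = 2$ this is the large sieve, and by duality
\begin{equation}\label{eq:sieve}
\sum_{\abs{n}\le N}\Big|\sum_i e(nx_i)\Big|^2\lesssim NR.
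\end{equation}

\section{Convergence}\label{sec:upper}

In this section we bound the number of places where a linear solution is large at some time. We begin with the evolution of the truncated Dirac comb,
\begin{equation*}
K(x,t) := \frac{1}{N}\sum_{n\in\Z}\varphi(n/N)\,e(nx+n^3t).
\end{equation*}

\subsection{Cubic Weyl sums}

For $(a,q) = 1$ and $b\in\Z$ we set
\begin{equation*}
G(q;a,b) := \frac{1}{q}\sum_{n \bmod q}e\Big(\frac{an^3+bn}{q}\Big).
\end{equation*}
We write $q = q_1q_3$, where $q_3$ is the product of the prime powers $p^h$ that divide $q$ exactly and have $h\ge 3$. We denote by $q'$ the denominator of $b/q$ in lowest terms.

\begin{lemma}\label{lem:Gauss}
For every $\varepsilon>0$,
\begin{equation*}
\abs{G(q;a,b)}\le C_\varepsilon q^\varepsilon\min\big\{q_1^{-1/2}q_3^{-1/3},\,(q')^{-1/2}\big\}.
\end{equation*}
\end{lemma}
\begin{proof}
By the Chinese remainder theorem $G$ is a product of sums of the same kind to prime power moduli, in which $a$ and $b$ are multiplied by units. A constant lost at each prime factor costs only $q^\varepsilon$, so we may assume that $q = p^h$. Let $p^j := (b,q)$, so that $q' = p^{h-j}$.

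If $h\le 2$, then $\abs{G}\lesssim p^{-h/2}$. For $h = 1$ this is Weil's bound. For $h = 2$, averaging over the shifts $n\mapsto n+pm$ leaves only the $n$ with $p\mid 3an^2+b$, which lie in at most three classes modulo $p$.

Suppose that $h\ge 3$. Hua's bound \cite[Lemma~4.1]{Vau} states that $\abs{G}\le C_\varepsilon q^{-1/2+\varepsilon}p^j$. It settles the case $j = 0$, and also the cases $j = 1$ and $h = 3$ when $p = 3$.

In the remaining cases the $n$ prime to $p$ contribute nothing. Indeed, if $p\neq 3$, the shift $n\mapsto n+p^{h-1}m$ changes the phase by $3an^2m/p$ modulo one. If $p = 3$, the shift $n\mapsto n+3^{h-2}m$ changes it by $an^2m/3$. Hence,
\begin{equation*}
G(p^h;a,b) = \frac{1}{p^{h}}\sum_{m \bmod p^{h-1}}e\Big(\frac{am^3}{p^{h-3}}+\frac{bm}{p^{h-1}}\Big).
\end{equation*}
If $j = 1$, the shift $m\mapsto m+p^{h-3}$ shows that this vanishes. If $j\ge 2$, it equals $p^{-1}G(p^{h-3};a,b/p^2)$. In this step $q$ is divided by $p^3$ and $q'$ is divided by at most $p$. Therefore, the bound $C_\varepsilon q^\varepsilon\min\{q^{-1/3},(q')^{-1/2}\}$ follows by induction on $h$, with the same constant.
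\end{proof}

\begin{lemma}\label{lem:Weyl}
Let $\eta>0$, let $N$ be large and let $1\le L\le N^{1/4-\eta}$. If $x,t\in\R$ and $\abs{K(x,t)}\ge 1/L$, then there are integers $q\ge 1$, $a$ and $b$, with $(a,q) = 1$, and powers of two $Y,Z\ge 1$ such that
\begin{equation*}
\Big|x-\frac{b}{q}\Big|\le\frac{Y}{N},\qquad \Big|t-\frac{a}{q}\Big|\le\min\Big\{\frac{Z}{N^3},\frac{1}{N^2}\Big\},
\end{equation*}
and
\begin{equation}\label{eq:structure}
\max\big\{q_1^{1/2}q_3^{1/3},(q')^{1/2}\big\}\,\max\big\{Y^{1/2},Z^{1/3}\big\}\lessapprox L.
\end{equation}
\end{lemma}
\begin{proof}
By Dirichlet's theorem $t = a/q+\beta$, with $(a,q) = 1$, $q\le N^2$ and $\abs{\beta}\le 1/(qN^2)$. Weyl's inequality \cite[Lemma~2.4]{Vau} and summation by parts give
\begin{equation*}
\abs{K(x,t)}\lessapprox (q^{-1}+N^{-1}+qN^{-3})^{1/4},
\end{equation*}
so the hypothesis forces $q\le N$. By Poisson summation,
\begin{equation}\label{eq:Poisson}
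K(x,t) = \sum_{b\in\Z}G(q;a,b)\,I\big(N(x-b/q),N^3\beta\big),
\end{equation}
where $I(y,z) := \int\varphi(\xi)e(y\xi+z\xi^3)\,d\xi$.

The integral decays faster than any power of $\abs{y}$ when $\abs{y}\ge 24\abs{z}$. In \eqref{eq:Poisson} we have $\abs{z}\le N/q$, and $y$ runs through a progression of step $N/q\ge 1$. Thus, the terms with $\abs{y}>N^{1+\varepsilon}/q$ add up to $O_\varepsilon(1/N)$, and there are $O(N^\varepsilon)$ other terms. It follows that the largest term satisfies $1/L\lessapprox\abs{G}\abs{I}$.

We claim that
\begin{equation*}
\abs{I(y,z)}\lesssim\min\{1,\abs{y}^{-1/2},\abs{z}^{-1/3}\}.
\end{equation*}
The last bound is van der Corput's lemma for the third derivative. For the second we split $[-2,2]$ into a bounded number of intervals. Where $3\abs{z}\xi^2\le\abs{y}/2$, the first derivative of the phase is piecewise monotone and at least $\abs{y}/2$ in size. Elsewhere, the second derivative has size $6\abs{z\xi}\ge 3\abs{z}\xi^2\ge\abs{y}/2$. The claim follows again from van der Corput's lemma.

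We take for $Y$ and $Z$ the least powers of two not smaller than $\max\{1,\abs{y}\}$ and $\max\{1,\abs{z}\}$, and we apply Lemma~\ref{lem:Gauss}.
\end{proof}

\subsection{Large values}

The next lemma, which goes back to Bourgain \cite{Bou89}, limits how often the differences of a separated set can be close to rationals.

\begin{lemma}\label{lem:pairs}
Let $\theta_1,\dots,\theta_R\in\T$ be $1/W$-separated, let $Y\ge 1$, and let $\mathcal Q$ be a set of integers in $[1,Q]$. The number of pairs $(i,j)$ such that $\theta_i-\theta_j$ is within $Y/W$ of $q^{-1}\Z$ for some $q\in\mathcal Q$ is at most
\begin{equation*}
CR^2\,\frac{Y}{W}\sum_{q\in\mathcal Q}q + C_\varepsilon W^\varepsilon QYR.
\end{equation*}
\end{lemma}
\begin{proof}
The bound is trivial if $Y>W/4$. Otherwise, a multiple $\Phi\ge 0$ of a Fej\'er kernel of degree at most $W$ satisfies $\Phi\ge 1$ on $[-Y/W,Y/W]$ and $0\le\hat\Phi\lesssim Y/W$. The number of pairs is at most
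\begin{equation*}
\sum_{i,j}\sum_{q\in\mathcal Q}\sum_{b \bmod q}\Phi\Big(\theta_i-\theta_j-\frac{b}{q}\Big) = \sum_n\hat\Phi(n)\Big|\sum_ie(n\theta_i)\Big|^2\sum_{q\in\mathcal Q,\ q\mid n}q.
\end{equation*}
The term $n = 0$ gives the first summand. For $n\neq 0$ the last sum is at most $C_\varepsilon W^\varepsilon Q$ by the divisor bound, and we use \eqref{eq:sieve}.
\end{proof}

For a general $c$ we will apply this lemma to the times. If $c$ is rational we can apply it to the positions, and this is the source of the gain.

\begin{theorem}\label{thm:large}
Let $F(x,t) := U^{k,c}_tg(x)$, where $g$ has degree at most $N$ and $\norm{g}_2\le 1$. Let $P\ge 1$, and if $k = 3$ assume that $P\le N^{1/4-\eta}$ for some fixed $\eta>0$. Suppose that $x_1,\dots,x_R\in\T$ are $1/N$-separated, that $t_1,\dots,t_R\in[0,1]$, and that $\abs{F(x_i,t_i)}^2\ge N/P$ for every $i$. Then,
\begin{equation*}
R\lessapprox P^\nu.
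\end{equation*}
\end{theorem}
\begin{proof}
We may assume that $N$ is large. If $k = 2$ we argue as in \cite{MV}. The Strichartz estimate of \cite{Bou93} is not affected by the translation, so $\norm{F}_{L^6(\T\times[0,1])}\lessapprox 1$ and $\norm{\partial_tF}_{L^6(\T\times[0,1])}\lessapprox N^2$. Since
\begin{equation*}
\sup_{0\le t\le 1}\abs{F}^6\lesssim\int_0^1\big(\abs{F}^6+\abs{F}^5\abs{\partial_tF}\big)\,dt,
\end{equation*}
from \eqref{eq:sampling} we get $R(N/P)^3\lessapprox N^3$, as desired.

From now on $k = 3$. We write $x_{ij} := x_i-x_j$ and $t_{ij} := t_i-t_j$, and we choose unimodular numbers $w_i$ with $w_iF(x_i,t_i)>0$. By the Cauchy--Schwarz inequality in the frequency variable,
\begin{align*}
R^2\frac{N}{P} &\le \sum_n\varphi(n/N)\Big|\sum_iw_i\,e\big(n(x_i-ct_i)+n^3t_i\big)\Big|^2\\
&\le N\sum_{i,j}\abs{K(x_{ij}-ct_{ij},t_{ij})}.
\end{align*}
We can discard the terms with $\abs{K}<1/(2P)$. Let $\mathcal N(L)$ be the number of pairs with $\abs{K}\ge 1/L$. Since $K$ is bounded,
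\begin{equation}\label{eq:Gram}
\frac{R^2}{P}\lesssim\sum_{\substack{1\le L\le 4P\\ L\textrm{ dyadic}}}\frac{\mathcal N(L)}{L}.
\end{equation}
Suppose that for some $\mu\ge 1$ and all these $L$ we know that
\begin{equation}\label{eq:count}
\mathcal N(L)\lessapprox R^2L^4/N+RL^\mu.
\end{equation}
Then \eqref{eq:Gram} gives $R\lessapprox RP^4/N+P^\mu$. As $P^4/N\le N^{-4\eta}$, we conclude that $R\lessapprox P^\mu$.

To prove \eqref{eq:count} we apply Lemma~\ref{lem:Weyl}, with $\eta/2$ in place of $\eta$, to each pair counted by $\mathcal N(L)$. We can fix $Y$ and $Z$ at the cost of a factor $(\log N)^2$.
\\[2mm]
\indent\textit{The case $c = 0$}
\\[2mm]
Here $x_{ij}$ is within $Y/N$ of a fraction with denominator $q'\lessapprox L^2/Y$. Lemma~\ref{lem:pairs}, with $W = N$, gives \eqref{eq:count} with $\mu = 2$.
\\[2mm]
\indent\textit{The case of rational $c$}
\\[2mm]
Let $d$ be the denominator of $c$. Since $x_{ij} = (x_{ij}-ct_{ij})+ct_{ij}$, this difference is within $O(Y/N)$ of $(b+ca)/q\in(dq)^{-1}\Z$. By \eqref{eq:structure} we have $q_1^{1/2}q_3^{1/3}\le L_1$, where $1\le L_1\lessapprox LY^{-1/2}$. Such a $q$ is at most $L_1^3$. Moreover, these $q$ are sparse: there are $O(V^{1/3})$ cube-full integers up to $V$, so their sum is at most
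\begin{equation*}
\sum_{q_3\le L_1^3}q_3\big(L_1^2q_3^{-2/3}\big)^2 = L_1^4\sum_{q_3\le L_1^3}q_3^{-1/3}\lesssim L_1^4\log N.
\end{equation*}
Since $YL_1^4\lessapprox L^4$ and $YL_1^3\lessapprox L^3$, Lemma~\ref{lem:pairs} gives \eqref{eq:count} with $\mu = 3$.
\\[2mm]
\indent\textit{The general case}
\\[2mm]
An interval $[t_0,t_0+N^{-3}]$ contains $t_i$ for only $O(P)$ indices. To see this, we expand $F(x_i,t_i)$ in a Taylor series around $t_0$. The $m$-th coefficient is a trigonometric polynomial with $L^2$ norm at most $(CN^3)^m/m!$. Hence, by \eqref{eq:sampling} and the triangle inequality, the sum of $\abs{F(x_i,t_i)}^2$ over these indices is $O(N)$.

We can thus pass to $R'\gtrsim R/P$ points whose times are $N^{-3}$-separated modulo one, and we use \eqref{eq:Gram} for this subfamily. By \eqref{eq:structure}, $t_{ij}$ is within $Z/N^3$ of a fraction with denominator $q\lessapprox L^3/Z$. Lemma~\ref{lem:pairs}, with $W = N^3$, gives
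\begin{equation*}
\mathcal N(L)\lessapprox (R')^2L^6/N^3+R'L^3.
\end{equation*}
This implies \eqref{eq:count} for the subfamily, with $\mu = 3$. Therefore, $R'\lessapprox P^3$ and $R\lessapprox P^4$.
\end{proof}

\begin{theorem}\label{thm:linear_upper}
Let $f\in H^s(\T)$, where $3/8<s\le 1/2$ if $k = 3$, and $1/3<s\le 1/2$ if $k = 2$. The divergence set of $U^{k,c}_tf$ has dimension at most $\nu(1-2s)$.
\end{theorem}
\begin{proof}
For $N = 2^{l+1}$ let $f_N := (S_l-S_{l-1})f$, which has degree at most $N$ and satisfies $\norm{f_N}_2\lesssim N^{-s}$. For a small $\eta>0$ we define
\begin{equation*}
A_N := \Big\{x\in\T \;\Big|\; \sup_{0\le t\le 1}\abs{U^{k,c}_tf_N(x)}>N^{-\eta}\Big\}.
\end{equation*}
We apply Theorem~\ref{thm:large}, with $P\simeq N^{1-2s+2\eta}$, to a maximal $1/N$-separated subset of $A_N$. This is allowed when $k = 3$ because $1-2s<1/4$. It follows that $A_N$ is covered by $\lessapprox P^\nu$ intervals of length $2/N$, so
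\begin{equation*}
\dim\limsup_NA_N\le\nu(1-2s+2\eta).
\end{equation*}
If $x$ lies in only finitely many $A_N$, then $S_lU^{k,c}_tf(x)$ converges uniformly for $t\in[0,1]$. The limit is continuous in $t$, so $x$ is a point of convergence. Finally, we let $\eta\to 0$.
\end{proof}

\section{Divergence}\label{sec:comb}

In this section we show that Theorem~\ref{thm:linear_upper} is sharp. We assume that either $k = 3$, or $k = 2$ and $c$ is irrational.

\subsection{Revivals of the Dirac comb}

Let $r := 1$ if $c = 0$, and $r := 0$ otherwise. We consider the comb whose frequencies are the integers $n\equiv r \pmod D$.

\begin{definition}
For $0<\tau<1$, the revival set $\mathcal R(D,\tau)$ consists of the points $y\in\T$ for which there is $t\in D^{-k}\Z\cap(0,\tau)$ with
\begin{equation}\label{eq:revival}
e\big(n(y-ct)+n^kt\big) = e\big(r(y+t)\big)\qquad\textrm{for all } n\equiv r \pmod D.
\end{equation}
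\end{definition}

\begin{lemma}\label{lem:dense}
For every $0<\tau<1$ there are a constant $C_\tau$ and infinitely many powers of two $D$ such that $\mathcal R(D,\tau)$ meets every interval of length $C_\tau D^{-\nu}$.
\end{lemma}
\begin{proof}
Suppose first that $c = 0$. Given $y = i/D^2$, with $i\in\Z$, we choose $1\le j\le D$ such that $D\mid i+3j$, and we set $t = j/D^2\le 1/D$. For $n = Dm+1$,
\begin{equation*}
ny+n^3t\equiv\frac{m(i+3j)}{D}+y+t\equiv y+t\pmod 1.
\end{equation*}
Hence, $\mathcal R(D,\tau)$ contains $D^{-2}\Z$ when $D>1/\tau$.

If $c\neq 0$, then $\mathcal R(D,\tau)$ contains $ct+D^{-1}\Z$ for every $t\in D^{-k}\Z\cap(0,\tau)$. The numbers $ct$ form a progression of step $\abs{c}D^{-k}$, whose length exceeds $1/D$ if $D$ is large. This settles the rational case.

Now let $c$ be irrational, and put $\gamma := 1/c$ and $\delta := \tau\abs{c}/2$. For large $D = 2^l$, Dirichlet's theorem gives a reduced fraction $a_l/b_l$ with
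\begin{equation*}
1\le b_l\le\delta D,\qquad \Big|D^{k-1}\gamma-\frac{a_l}{b_l}\Big|\le\frac{1}{b_l\delta D}.
\end{equation*}
We claim that $b_l>\delta D/10$ for infinitely many $l$. Otherwise, for all large $l$,
\begin{equation*}
\Big|2^{k-1}\frac{a_l}{b_l}-\frac{a_{l+1}}{b_{l+1}}\Big|\le\frac{4b_{l+1}+b_l/2}{\delta D}\cdot\frac{1}{b_lb_{l+1}}<\frac{1}{b_lb_{l+1}},
\end{equation*}
so the left side vanishes. The rationals $2^{-l(k-1)}a_l/b_l$ are then eventually constant. This is impossible, because they converge to $\gamma$.

We fix a large $l$ as in the claim and write $a/b$ for $a_l/b_l$. By periodicity it is enough to find a point of $\mathcal R(D,\tau)$ near a given $x\in[0,1/D)$. Let $j$ run through the $b$ consecutive integers that have the sign of $c$ and satisfy $2\le\abs{j}\le b+1$. The times $t^*_j := \gamma(x+j/D)$ lie in $[\abs{\gamma}/D,\,\tau/2+2\abs{\gamma}/D]$, and
\begin{equation*}
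\Big|D^kt^*_j-D^k\gamma x-\frac{ja}{b}\Big|\le\frac{\abs{j}}{b\delta D}\le\frac{2}{b}.
\end{equation*}
Since $ja$ covers all the classes modulo $b$, there are $j$ and $t\in D^{-k}\Z$ with $\abs{t-t^*_j}\le 3/(bD^k)$. Then $t\in(0,\tau)$, the point $y := ct-j/D$ belongs to $\mathcal R(D,\tau)$, and
\begin{equation*}
\abs{y-x} = \abs{c}\abs{t-t^*_j}\le\frac{60}{\tau}D^{-k-1}.
\end{equation*}
This proves the lemma, because $\nu = k+1$.
\end{proof}

\begin{theorem}\label{thm:linear_lower}
Let $0<s<1/2$. There are a real $f\in H^s(\T)$ with mean zero and a set $E\subset\T$ with the following properties. If $x\in E$, then $U^{k,c}_tf(x)$ exists for every dyadic rational $t\in[0,1]$, and it is unbounded as $t\to 0^+$ along these times. If $\nu(1-2s)\le 1$, then $\dim E\ge\nu(1-2s)$; otherwise, $E$ has full measure.
\end{theorem}
\begin{proof}
We write $U_t$ for $U^{k,c}_t$. Let $D_1 := 1$, and for $j\ge 2$ let $D_j$ be given by Lemma~\ref{lem:dense} with $\tau = 1/j$. We take $D_j$ sufficiently large in terms of $j$ and of the previous choices. We choose integers $M_j$ such that
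\begin{equation*}
N_j := 2D_jM_j\simeq D_j^{(1+1/j)/(1-2s)},
\end{equation*}
and we define the truncated combs
\begin{equation*}
f_j(x) := \frac{j!}{M_j}\sum_{m=1}^{M_j}\cos\big(2\pi(D_jm+r)x\big).
\end{equation*}
They satisfy $\abs{U_tf_j}\le j!$ and
\begin{equation*}
\norm{f_j}_2^2\le j!^2\frac{D_j}{N_j},\qquad \norm{f_j}_{H^s}^2\lesssim j!^2D_j^{-1/j}\le 4^{-j}.
\end{equation*}
Hence, $f := \sum_{j\ge 2}f_j$ belongs to $H^s(\T)$.

Let $E_j$ be the set of points within $1/(jN_j)$ of $\mathcal R(D_j,1/j)$. If $x\in E_j$, then by \eqref{eq:revival} there is a time $t_j\in D_j^{-k}\Z\cap(0,1/j)$ such that
\begin{equation}\label{eq:peak}
U_{t_j}f_j(x) = j!\,\big(\cos(2\pi rx)+O(1/j)\big).
\end{equation}

We must prevent the later combs from cancelling this peak. Let $B_j$ be the set of $x$ for which $\abs{S_lU_tf_j(x)}>2^{-j}$ for some $l$ and some $t\in D_{j-1}^{-k}\Z\cap[0,1]$. This involves $O(D_{j-1}^k\log N_j)$ different polynomials. By \eqref{eq:sampling}, the set $B_j$ is covered by
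\begin{equation*}
O\big(4^jj!^2D_{j-1}^kD_j\log N_j\big)\le N_j^{1-2s}
\end{equation*}
intervals of length $2/N_j$. Thus, $B := \limsup_jB_j$ has dimension at most $1-2s$. The grids $D_j^{-k}\Z$ are nested and exhaust the dyadic rationals. By dominated convergence, if $x\notin B$ and $t\in[0,1]$ is a dyadic rational, then $U_tf(x)$ exists and equals $\sum_jU_tf_j(x)$.

We let $E$ be the set of $x\notin B\cup\{\pm 1/4\}$ that belong to $E_j$ for all large $j$. For $x\in E$ and large $j$, \eqref{eq:peak} gives
\begin{equation*}
\abs{U_{t_j}f(x)}\ge j!\,\big(\abs{\cos(2\pi rx)}-O(1/j)\big)-\sum_{i<j}i!-\sum_{i>j}2^{-i}\longrightarrow\infty.
\end{equation*}

It remains to measure $E$. Put $\rho_j := C_{1/j}D_j^{-\nu}$ and $\ell_j := 2/(jN_j)$. If $\nu(1-2s)>1$, then $\rho_j<\ell_j$ for large $j$. In this case $E_j = \T$, and $E$ has full measure.

If $\nu(1-2s)\le 1$, then $\ell_j\le\rho_j$. Every interval of length $\ell_{j-1}$ contains $m_j\simeq\ell_{j-1}/\rho_j$ intervals of length $\ell_j$ that lie in $E_j$ and are $\rho_j$-separated. This defines a Cantor set inside $\bigcap_jE_j$. By the standard bound for such sets \cite[Example~4.6]{Fal}, its dimension is at least
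\begin{equation*}
\liminf_j\frac{\log m_{j}}{-\log(m_{j+1}\rho_{j+1})} = \lim_j\frac{\nu\log D_j}{\log N_j} = \nu(1-2s).
\end{equation*}
Removing $B\cup\{\pm 1/4\}$ does not change the dimension, because $\nu>1$.
\end{proof}

\subsection{The KdV equation}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By Lemma~\ref{lem:smoothing}, $u$ and $U^{3,c}_tf$ have the same divergence set, and \eqref{eq:blow} holds at the same points for both. The upper bound is then Theorem~\ref{thm:linear_upper}. For the converse we add the constant $c$ to the function in Theorem~\ref{thm:linear_lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KdV}]
If $3/8<s\le 1/2$, then $\dim\Div(f)\le 4(1-2s)<1$. This gives the first assertion for every $s>3/8$.

Let $0\le s<3/8$. We denote by $\mathcal G_j$ the set of $f\in H^s(\T;\R)$ for which
\begin{equation}\label{eq:Baire}
\{x\in\T\mid\abs{u(x,t)}>j\textrm{ for some dyadic rational } t\in(0,1/j)\}
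\end{equation}
has measure greater than $1-1/j$. For each $f\in\mathcal G_j$ finitely many times are enough to exceed this measure. Since the flow is continuous in $L^2$, the set $\mathcal G_j$ is open.

It is also dense. Let $g$ be a real trigonometric polynomial with irrational mean $c$, and let $f$ be given by Theorem~\ref{thm:linear_lower} for this $c$ and some exponent in $(s,3/8)$. By Lemma~\ref{lem:smoothing}, $g+\varepsilon f\in\mathcal G_j$ for every $\varepsilon>0$.

Thus, $\bigcap_j\mathcal G_j$ is residual. The sets \eqref{eq:Baire} decrease with $j$, so for a datum in this intersection all of them have full measure. This proves \eqref{eq:blow} almost everywhere.
\end{proof}

\subsection{Closed vortex filaments}

\begin{proof}[Proof of Theorem~\ref{thm:filament}]
The upper bound follows from \eqref{eq:curvature}, Lemma~\ref{lem:smoothing} and Theorem~\ref{thm:linear_upper}.

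For the examples we may assume that $s>1/6$. Given an irrational $\theta$, let $f$ be the function in Theorem~\ref{thm:linear_lower} for $k = 2$ and $c = 2\theta$. By \eqref{eq:curvature} and Lemma~\ref{lem:smoothing}, it suffices to find, for one such $\theta$, a closed curve for which $e(-\theta x)\psi$ is the sum of a non-zero multiple of $f$ and a smooth periodic function.

For $\psi\in L^2([0,1];\mathbb C)$ we solve \eqref{eq:frame} from a fixed initial point and frame, and we denote by $\mathcal E(\psi)$ the point and the frame at $x = 1$. This is a smooth map into the six-dimensional group of rigid motions. The curve closes, with $\vc n(1) = e(\theta)\vc n(0)$, exactly when $\mathcal E(\psi)$ is the corresponding rotation $O_\theta$ of the initial frame about its tangent.

Let $\psi_0$ be the curvature of a non-circular ellipse $X$ of length one, so that $\mathcal E(\psi_0) = O_0$. We claim that the derivative of $\mathcal E$ at $\psi_0$ maps $C^\infty_0((0,1);\mathbb C)$ onto the tangent space. By variation of constants, its image is spanned by the infinitesimal rotations about the normal lines of the ellipse. These are the pairs $(\vc e,X(x)\times\vc e)$, with $\vc e$ normal at $X(x)$. If $(\vc a,\vc b)$ is orthogonal to all of them, then the field $z\mapsto\vc a+\vc b\times z$ is tangent to the ellipse. Its flow consists of rigid motions that preserve the ellipse. There are only finitely many such motions, so $\vc a = \vc b = 0$, and the claim follows.

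We choose $\phi_1,\dots,\phi_6\in C^\infty_0((0,1);\mathbb C)$ whose images form a basis. By the implicit function theorem, if $\theta$ is a small irrational number and then $\varepsilon>0$ is small, there are real numbers $\alpha_i$ such that
\begin{equation*}
\psi := e(\theta x)(\psi_0+\varepsilon f)+\sum_{i=1}^6\alpha_i\phi_i
\end{equation*}
satisfies $\mathcal E(\psi) = O_\theta$. The resulting curve is closed, and $e(-\theta x)\psi$ has the required form. Finally, $e(-\theta x)\vc n\in H^1(\T)$, so \eqref{eq:frame} shows that the curve is in $H^{2+s}$.
\end{proof}

\section{The Schr\"odinger Equation in $H^{1/4}$}\label{sec:endpoint}

At the times $j/p^2$, with $p$ prime, a Dirac comb with $p$ teeth produces exactly the exponent $1/4$. In this section we improve on that example by a factor $1+c_0p^{-2/3}$, and then we multiply the gains of many primes.

For a function $t:\Z/q\Z\to\Z/q\Z$ we consider the matrix
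\begin{equation*}
\mathsf A_t := \Big(e\Big(\frac{nx+n^2t(x)}{q}\Big)\Big)_{x,n\in\Z/q\Z}.
\end{equation*}
We denote by $\Lambda(q)$ the largest value of $\norm{\mathsf A_t}_{\ell^2\to\ell^2}^2$.

\begin{lemma}\label{lem:local}
There is $c_0>0$ such that $\Lambda(p^2)\ge p^3(1+c_0p^{-2/3})$ for every prime $p>8000$.
\end{lemma}
\begin{proof}
Let $\Gamma\subset(\Z/p\Z)^2$ be a set on which $(y,z)\mapsto z-y$ is a bijection onto $\Z/p\Z$. For $0\le a<p$ and $(y,z)\in\Gamma$ we put
\begin{equation*}
t = a+py,\qquad x = pz-t.
\end{equation*}
Every $x\in\Z/p^2\Z$ appears exactly once, so this defines a function $t(x)$.

We write $n = m+h$, where $2h\equiv 1\pmod{p^2}$. Then $nx+n^2t$ equals $m(x+t)+m^2t$ plus a term independent of $m$, which does not affect the norm. After removing that term, the sum of the entries in column $m$ is
\begin{equation*}
\Sigma(m) = \hat\Gamma(m)\sum_{a=0}^{p-1}e\Big(\frac{m^2a}{p^2}\Big),\qquad \hat\Gamma(m) := \sum_{(y,z)\in\Gamma}e\Big(\frac{mz+m^2y}{p}\Big).
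\end{equation*}
If $p\mid m$, then $\Sigma(m) = p^2$. If $m = m_0+pm_1$, with $1\le m_0<p$, then Parseval's identity in $m_1$ gives $\sum_{m_1}\abs{\Sigma(m)}^2 = p^2\abs{\hat\Gamma(m_0)}^2$. Testing the transposed matrix on the constant vector, we get
\begin{equation}\label{eq:gain}
\Lambda(p^2)\ge\frac{1}{p^2}\sum_m\abs{\Sigma(m)}^2 = p^3+\sum_{m_0=1}^{p-1}\abs{\hat\Gamma(m_0)}^2.
\end{equation}

To choose $\Gamma$, let $M := \floor{p^{1/3}/20}$ and $w := \floor{p/(20M^2)}$. Each integer in $[1,p]$ can be written in one way as $wz'-y'$, with $0\le y'<w$, and then $1\le z'\le 41M^2$. We let $\Gamma$ consist of the $p$ pairs
\begin{equation*}
(y,z) = (w^{-2}y',w^{-1}z')\pmod p.
\end{equation*}
Since $z-y = w^{-2}(wz'-y')$, this is an admissible choice. For $m_0\equiv wj$, with $1\le j\le M$, we have
\begin{equation*}
m_0z+m_0^2y\equiv jz'+j^2y'\pmod p,\qquad 0\le jz'+j^2y'\le p/10.
\end{equation*}
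Hence, $\abs{\hat\Gamma(m_0)}\ge p/2$ for $M$ non-zero classes $m_0$, and \eqref{eq:gain} gives $\Lambda(p^2)\ge p^3+Mp^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
By Lemma~\ref{lem:smoothing}, with $\theta = 0$, it is enough to prove the theorem for $U_t := U^{2,0}_t$.

We let $q$ run through the products $\prod_{8000<p\le J}p^2$, with $J$ large. By the Chinese remainder theorem $e(b/q) = \prod_pe(\lambda_pb/p^2)$ for certain units $\lambda_p$, and these units can be absorbed in $x$ and $t$. Hence, a tensor product of matrices $\mathsf A_t$ for the moduli $p^2$ is, after reordering, a matrix $\mathsf A_t$ for the modulus $q$. Since $\log q\simeq J$ and $\sum_{p\le J}p^{-2/3}\simeq J^{1/3}/\log J$, Lemma~\ref{lem:local} gives
\begin{equation*}
\Lambda(q)\ge q^{3/2}\Omega(q),\qquad \Omega(q) := \exp\Big(c_1\frac{(\log q)^{1/3}}{\log\log q}\Big),
\end{equation*}
for some $c_1>0$. In other words, there are a polynomial $g$ of degree at most $q$, with $\norm{g}_2 = 1$, and times $t(x)\in q^{-1}\Z\cap[0,1)$ such that
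\begin{equation*}
\sum_{x=1}^q\abs{U_{t(x)}g(x/q)}^2\ge q^{3/2}\Omega(q).
\end{equation*}

Some time interval of length $1/\log q$ accounts for a fraction $\gtrsim 1/\log q$ of this sum. Replacing $g$ by $U_{j/q}g$, for a suitable integer $j$, we move the times in that interval into $\mathcal T_q := q^{-1}\Z\cap(0,2/\log q]$. The union of the finite sets $\mathcal T_q$ can be arranged in a sequence $t_m\to 0^+$. By \eqref{eq:sampling},
\begin{equation}\label{eq:L2_lower}
\Big\lVert\sup_m\abs{U_{t_m}g}\Big\rVert_2^2\gtrsim\frac{q^{1/2}\Omega(q)}{\log q}.
\end{equation}

Let $\mathcal H$ be the Hilbert space defined by the weight in the statement. Suppose that $f\mapsto\sup_m\abs{U_{t_m}f}$ were bounded from $\mathcal H$ to $L^{2,\infty}(\T)$. Since $\abs{U_tg}\lesssim q^{1/2}$, integration of the distribution function would bound the left side of \eqref{eq:L2_lower} by $Cq^{1/2}e^{(\log q)^\sigma}\log q$. This is false for large $q$, because $\sigma<1/3$.

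We finish with Stein's maximal principle \cite{Ste}. It says that if the maximal function of a sequence of bounded, translation invariant operators on $L^2(\T)$ is not of weak type $(2,2)$, then it is infinite almost everywhere for some function in $L^2(\T)$. We apply it to the operators $U_{t_m}$ composed with the Fourier multiplier that identifies $L^2(\T)$ with $\mathcal H$. We obtain $f\in\mathcal H$ with $\sup_m\abs{U_{t_m}f} = \infty$ almost everywhere. Each $U_{t_m}f$ is finite almost everywhere, so the upper limit is infinite as well.
\end{proof}

\end{document}
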